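# Lower Bounds on the Length of Proofs and Signatures From Random Oracles

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that proofs and signatures built from a random oracle alone must have length nearly quadratic in the security parameter.

Consider a succinct non-interactive argument for 3SAT whose honest prover asks $q$ queries, and in which a $t$-query prover can cheat with probability at most $\varepsilon$. Under the randomized exponential-time hypothesis, its proofs must have $\Omega(\log t\cdot\log(t/\varepsilon)/\log q)$ bits. This matches the construction of Chiesa and Yogev (CRYPTO '21) up to logarithmic factors. The bound was previously known only for non-adaptive verifiers with a strengthened, "salted" form of soundness (Haitner, Nukrai and Yogev, CRYPTO '22). We remove both restrictions.

We also prove, unconditionally, that in every $q$-query one-time signature scheme with black-box security $2^\lambda$, the verification key and a signature together have $\Omega(\lambda^2/\log q)$ bits. Winternitz signatures are therefore optimal up to a constant factor. Both results apply once the adversary's query budget exceeds a fixed polynomial in that of the honest parties.

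## 1 Introduction

A *succinct non-interactive argument* (SNARG) certifies an NP statement with a proof much shorter than the witness. SNARGs and digital signatures can both be built from an ideal hash function and nothing else [Mic00, Lam79, Mer89]. Such constructions are attractive because they need no algebraic assumption. Their main drawback is length. For $\lambda$ bits of security they send roughly $\lambda$ hash values of roughly $\lambda$ bits each, while algebraic constructions send a few group elements.

Guessing attacks only show that $\Omega(\lambda)$ bits are needed. The gap leaves room for better constructions, and Chiesa and Yogev [CY21] did improve on Micali's SNARG more than 25 years after it appeared. For soundness error $\varepsilon$ against $t$-query provers, they reduced the length from $\tilde O(\log^2(t/\varepsilon))$ to $\tilde O(\log t\cdot\log(t/\varepsilon))$.

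This paper asks whether some other use of the oracle could give proofs or signatures of nearly linear length. We show that it cannot.

### 1.1 Our results

Adversaries are computationally unbounded and are charged only for oracle queries. Our main result says that only easy languages have short arguments.

**Theorem 1.1.** *Suppose a language has a non-interactive argument in the random oracle model with $s$-bit proofs, completeness $2/3$ and $(t,\varepsilon)$-soundness, where $\varepsilon\le 1/3$. Suppose the prover asks at most $q$ queries, and the verifier is deterministic, asks at most $v$ adaptive queries and runs in time $\tau$. Put $\kappa=\log(t/\varepsilon)$ and assume $t\ge(512\,qv\kappa)^4$. If*
$$s\le \frac{\log t\cdot\log(t/\varepsilon)}{64\log q},$$
*then the language has a bounded-error randomized algorithm, using no oracle, that runs in time $2^{O(\kappa^2/\log q)}\cdot\mathrm{poly}(\tau)$.*

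The randomized exponential-time hypothesis (rETH) states that, for some $\delta>0$, no such algorithm decides $n$-variable 3SAT in time $2^{\delta n}$. Consider an argument for 3SAT as above, with a polynomial-time verifier, in the succinct range $\kappa^2/\log q=o(n)$. Under rETH, its length must exceed the displayed bound for infinitely many $n$. In particular, if the soundness error is at most $t/2^\lambda$ for every $t$, then taking $t=2^{\lambda/2}$ gives $s>\lambda^2/(128\log q)$.

Some hardness assumption is necessary here, since the empty proof suffices if $\mathrm{P}=\mathrm{NP}$. For signatures we need none. In the next theorem, $q$ is the total number of oracle output bits used by key generation, signing and verification.

**Theorem 1.2.** *There is a constant $C$ such that the following holds. In every one-time signature scheme for $\lambda$-bit messages with black-box security $2^\lambda$ and $q\le 2^{\lambda/C}$, the verification key and a signature together have at least $\lambda^2/(C\log q)$ bits.*

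This is tight for $q\ge\lambda^3$. The Winternitz scheme [Mer89], with chains of length $u$ and a hashed verification key, has $q=O(u\lambda^2)$ and total length $O(\lambda^2/\log u)$. Since the theorem needs only one-time security, it also covers many-time schemes.

Both theorems allow imperfect completeness. Section 6 gives two extensions.

**Randomized verifiers.** Both bounds hold, with different constants, when the verifier tosses coins.

**Interaction.** The $\Omega(\lambda^2/\log q)$ bound holds for the prover's communication in constant-round public-coin arguments, such as Kilian's [Kil92].

### 1.2 Prior work

Our starting point is the attack of Barak and Mahmoody [BM07], who showed that a $q$-query one-time signature scheme has black-box security at most $2^{(1+o(1))q}$. Building on Impagliazzo and Rudich [IR89], their adversary learns the likely oracle queries and invents answers to the others. A count of the possible overlaps between query sets then shows that the verifier can be made to miss every invented answer. They bound the number of queries and do not study length.

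Chiesa and Yogev [CY20] proved barriers for arguments whose verifier asks very few queries. Their approach guesses which of the prover's queries the verifier will check, and then evaluates the resulting game.

The closest work is that of Haitner, Nukrai and Yogev [HNY22]. They proved the bound of Theorem 1.1, up to constants and under rETH, with two restrictions. The verifier must be *non-adaptive*. The argument must also have *salted soundness*, meaning that it stays sound when the cheating prover may resample oracle answers. They use the shortness of the proof to reduce the verifier to about $s/\log t$ important queries, and then apply [CY20]. We keep this outline but obtain the important queries differently. For general arguments, the best previous bound we know of is the folklore $\Omega(\log(t/\varepsilon))$.

Our evaluation of a game by sampling follows Goldreich and Håstad [GH98] and Kearns, Mansour and Ng [KMN02].

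For signatures, Gennaro et al. [GGKT05] bound the number of calls to a one-way permutation, and Bleichenbacher and Maurer [BlM96] study the efficiency of graph-based schemes. Christ et al. [CKMMP26] bound the verifier's queries in vector commitments. They also describe a recent strengthening of [BM07] (their reference [CHMY26]) for signatures with a non-adaptive verifier and salted soundness. Theorem 1.2 needs neither restriction.

## 2 Our techniques

It helps to recall why the known constructions are long. Micali's prover hashes a long string and opens $k$ of its positions. A cheater who prepares for just one set of positions succeeds with probability about $q^{-k}$ per attempt. So $k$ must be at least about $\log(t/\varepsilon)/\log q$, and each opening costs about $\log t$ bits. We want to show that every argument behaves as if it had only $s/\log t$ openings.

**First attempt.** Simulate the honest prover, guess which of its queries the verifier will repeat, and invent the answers to all the others. This works with probability about $q^{-v}$, which is useless when $v$ is large.

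**Second attempt.** Following [BM07], first learn the heavy queries, and guess only the remaining ones. We cannot sample the prover's queries without a witness, so we call a query heavy if the *verifier* is likely to ask it on a *uniformly random* proof. Pointing the verifier at a light query should cost about $\log t$ bits of the proof. However, a single such query can lead to many others, as in a hash chain, so there may still be too much to guess.

**The actual attack.** We alternate learning and guessing. The prover names one light query, which we call a *hint*. We condition on the verifier asking it, and learn again. Each hint sharply reduces the expected fraction of proofs that are consistent with all the hints. There are only $2^s$ proofs, so $O(s/\log t)$ hints suffice.

The result is a game with few moves, and a nearly optimal strategy for it can be computed without the witness. The game runs against a single oracle that is never resampled, so ordinary soundness applies.

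**Signatures.** Here the hints are queries of the key generator. If every signature needs only $k$ hints, there are only about $q^k$ possible hint patterns. A forger who samples a fake signing key, as in [BM07], soon hits the pattern it has already seen.

Bounding the number of hints is harder in this setting, because an adaptive verifier may read oracle values before the learner does. An entropy argument in Section 5.1 shows that this advance knowledge costs only a constant factor.

## 3 Preliminaries

### 3.1 Basic probability facts

Logarithms are in base 2. We write $H$ for Shannon entropy, and we use the chain rules for entropy and for Kullback–Leibler divergence.

**Fact 3.1.** *Consider at most $A$ averages, each of $S$ independent $[0,1]$-valued random variables. The expectation of the largest absolute deviation of an average from its mean is at most $\sqrt{\ln(2A)/(2S)}$.*

This is the standard maximal inequality that follows from Hoeffding's lemma.

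For $y\in[-1,1]$, let $1-\phi(y)$ be the entropy of a $\pm1$-valued bit with mean $y$. Equivalently, $\phi(y)$ is the divergence of that bit from a fair one.

**Fact 3.2.** *The function $\phi$ is convex, and $y^2/2\le\phi(y)\le y^2$. Moreover, whenever $y$ and $y-\delta$ lie in $[-1,1]$,*
$$\phi(y)-\phi(y-\delta)\le\tfrac34\phi(y)+\tfrac12\delta^2 .$$

*Proof.* The first sentence follows from $\phi(y)=\frac1{\ln2}\sum_{i\ge1}\frac{y^{2i}}{2i(2i-1)}$ and $\phi(1)=1$. For the second, $\phi(y-\delta)\ge (y-\delta)^2/2\ge y^2/4-\delta^2/2\ge\phi(y)/4-\delta^2/2$. ∎

### 3.2 Arguments and signatures in the random oracle model

The *random oracle* is a uniformly random function $O:D\to\Sigma$, where $D$ is a finite set of strings and $\Sigma$ is the set of strings of some fixed length. We assume that no honest algorithm repeats one of its own queries, and that $q\ge2$ and $s,v\ge1$.

A *list* $L$ is a set of query/answer pairs. We write $x\in L$ if $x$ is one of its queries, and $O\supseteq L$ if $O$ agrees with it.

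**Definition 3.3.** A *non-interactive argument* for a language consists of an oracle prover and an oracle verifier.

- It has *completeness* $c$ if, on every instance in the language, the verifier accepts the prover's output with probability at least $c$.
- It is *$(t,\varepsilon)$-sound* if, on every other instance, no $t$-query algorithm outputs an accepted proof with probability more than $\varepsilon$.

Probabilities are over the oracle and all coins. The prover may hold a witness, and its running time is unrestricted. All numerical parameters are efficiently computable from the instance.

**Definition 3.4.** A *signature scheme* consists of oracle algorithms $(\mathsf{Gen},\mathsf{Sign},\mathsf{Ver})$, where $\mathsf{Gen}$ outputs a signing key and a verification key $VK$. For every message, an honest signature must verify with probability at least $2/3$.

A *forger* receives $VK$ and a signature on one message chosen independently of $VK$. It succeeds if it outputs a valid signature on a different message. As in [BM07], the scheme has one-time *black-box security* $2^\lambda$ if, for every $t\ge 1$, no $t$-query forger succeeds with probability more than $t/2^\lambda$.

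Verifiers are deterministic until Section 6.

## 4 Proof of the main result

Fix an instance, so that the verifier $V$ takes only a proof $\pi\in\{0,1\}^s$. We construct a prover that needs no witness.

**Theorem 4.1.** *There is a randomized oracle algorithm $U$ with the following properties. It is given a $v$-query, time-$\tau$ verifier $V$ for $s$-bit proofs, and integers $q\ge2$, $k\ge0$, $N\ge1$. Let $K=(q+1)^k$.*

1. *$U$ asks at most $2^{11}N(k+1)q^2v^2\,4^{s/(k+1)}$ queries.*
2. *$U$ runs in expected time $(2^sqKNv\tau)^{O(1)}(2Ksv)^{O(k)}$.*
3. *If some $q$-query prover $P$ convinces $V$ with probability $c$, then $U$ convinces $V$ with probability at least*
$$\frac{4c-1}{3}\cdot\frac{N}{N+16K}.$$

*Proof of Theorem 1.1 from Theorem 4.1.* Take $k=\lfloor\kappa/(8\log q)\rfloor$ and $N=\lceil144\,\varepsilon K\rceil$. Then
$$K\le q^{2k}\le(t/\varepsilon)^{1/4},\qquad N\le2^7t^{1/4},\qquad 4^{s/(k+1)}\le t^{1/4},\qquad k+1\le\kappa .$$
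So $U$ asks at most $2^{18}\kappa q^2v^2\sqrt t\le t$ queries. On an instance outside the language, it therefore succeeds with probability at most $\varepsilon$. On an instance in the language, it succeeds with probability at least
$$\frac59\cdot\frac{9\varepsilon}{9\varepsilon+1}\ge\frac54\,\varepsilon .$$

We distinguish the two cases by running $U$ and $V$ a total of $O(1/\varepsilon)$ times, each time with a fresh, lazily sampled oracle. Each of $s$, $\log(qKNv/\varepsilon)$ and $k\log(2Ksv)$ is $O(\kappa^2/\log q)$, so the expected running time is as claimed. By Markov's inequality, we may cut the algorithm off at a constant multiple of that time. ∎

We now prove Theorem 4.1. Set
$$R=\lceil2^{(s+4)/(k+1)}\rceil,\qquad M=2vq^2R^2,\qquad J=2^{s+5}q^{k+1}.$$

**Weights.** Let $Q^O(\pi)$ be the set of queries asked by $V^O(\pi)$. For a list $L$ and a set of queries $X$, define
$$w(L,X)=\Pr[X\subseteq Q^O(\pi)],$$
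where $\pi$ is uniform in $\{0,1\}^s$ and $O$ is uniform subject to $O\supseteq L$. A *trial for $L$* is a sample of the set $Q^O(\pi)$ from this experiment. A trial is produced by simulation and needs no real queries.

Three properties follow directly from the definition. In each, the oracle is uniform subject to $O\supseteq L$.

- **(W1)** If $L'$ is obtained from $L$ by asking further queries, chosen adaptively and with independent coins, then $\mathbb E\,w(L',X)=w(L,X)$.
- **(W2)** $\sum_x w(L,X\cup\{x\})\le v\,w(L,X)$.
- **(W3)** $\Pr[\exists\pi:\ X\subseteq Q^O(\pi)]\le2^sw(L,X)$.

**Learning.** A *learning step* for $(L,X)$ makes $J$ trials for $L$. If some trial contains $X$, the step takes the first such trial, asks all its queries to the real oracle, and adds the results to $L$.

The procedure $\mathsf{Learn}(L,X)$ picks $m\in\{0,\dots,M-1\}$ uniformly, performs $m$ successive learning steps, and returns the final list.

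**The hint game.** The game starts from a list $L$, with an oracle that is uniform subject to $O\supseteq L$. Set $X=\emptyset$ and $L\leftarrow\mathsf{Learn}(L,X)$. At a position $(L,X)$, the player makes one of two kinds of move.

- **Hint**, allowed if $|X|<k$. The player names a query $x\notin L$. It is asked and added to $L$ and to $X$. Then $L\leftarrow\mathsf{Learn}(L,X)$.
- **Stop.** The player names a proof $\pi$. It wins if $V^O(\pi)$ accepts and $X\subseteq Q^O(\pi)$.

The player has no other access to the oracle. So, given any history, the oracle is uniform subject to the current list. The optimal winning probability thus depends only on the position, and is given by backward induction.

Let $c(L)$ be the probability that $P$ convinces $V$, conditioned on $O\supseteq L$. We prove two lemmas below.

**Lemma 4.2.** *In the game started from any list $L$, some player wins with probability at least $(c(L)-1/8)/K$.*

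**Lemma 4.3.** *There is a player that does not use $P$ and that, from any list $L$, wins with probability within $1/(16K)$ of the optimum. Its expected running time is $(2^sqKv\tau(|L|+1))^{O(1)}(2Ksv)^{O(k)}$.*

**The adversary's algorithm.** $U$ starts with the empty list and performs $N$ rounds. In each round it does the following.

1. It plays the hint game from its current list, using the player of Lemma 4.3.
2. It runs $V$ on the resulting proof with the real oracle, and adds these queries to its list.

At the end, $U$ outputs an accepted proof if it has found one.

**Analysis.** A round asks at most $(k+1)(M-1)v+k+v\le(k+1)Mv$ queries. Since $R^2\le2^{10}4^{s/(k+1)}$, this gives item 1. Item 2 follows from Lemma 4.3.

For item 3, let $L_i$ be the list after $i$ rounds, and let $c_i=c(L_i)$. This is a $[0,1]$-valued martingale with $c_0=c$. Let $\mathcal G$ be the event that $c_0,\dots,c_{N-1}$ are all at least $1/4$. Stopping the martingale when it first falls below $1/4$ gives
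$$c\le\Pr[\mathcal G]+\tfrac14(1-\Pr[\mathcal G]),$$
so $\Pr[\mathcal G]\ge(4c-1)/3$.

By the two lemmas, whenever $c_i\ge1/4$, round $i+1$ finds an accepted proof with conditional probability at least $(c_i-3/16)/K\ge1/(16K)$. Let $u$ be the probability that some round finds one. Summing over the first successful round,
$$u\ \ge\ \frac1{16K}\sum_{i=0}^{N-1}\Pr[c_i\ge\tfrac14\text{ and the first $i$ rounds fail}]\ \ge\ \frac{N}{16K}\,(\Pr[\mathcal G]-u).$$
Rearranging gives item 3. ∎

### 4.1 Proof of Lemma 4.2

We first show that after learning, even the best hint has small weight. Put
$$w^*(L,X)=\max_{x\notin L}w(L,X\cup\{x\}),$$
where the maximum of the empty set is $0$.

**Claim 4.4.** *If $L'=\mathsf{Learn}(L,X)$, then $\mathbb E\,w^*(L',X)\le w(L,X)/(qR)+1/J$.*

*Proof.* For a list $\Lambda$, let $\Psi(\Lambda)=\sum_{x\notin\Lambda}w(\Lambda,X\cup\{x\})$. By (W1), a learning step from $\Lambda$ decreases $\Psi$ in expectation by exactly
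$$\sum_{x\notin\Lambda}\Pr[x\text{ is asked}]\cdot w(\Lambda,X\cup\{x\}).$$

Call $\Lambda$ *large* if $w(\Lambda,X)\ge1/J$. From a large list, some trial contains $X$ with probability at least $1/2$, and so
$$\Pr[x\text{ is asked}]\ge \frac{w(\Lambda,X\cup\{x\})}{2\,w(\Lambda,X)}.$$
The expected decrease is therefore at least $w^*(\Lambda,X)^2/(2w(\Lambda,X))$ from a large list. It is nonnegative from any list.

Over $M$ steps the total decrease is at most $\Psi(L)$, and $\Psi(L)\le v\,w(L,X)$ by (W2). The list $L'$ is the one at the start of a uniformly chosen step. Hence
$$\mathbb E\left[\mathbf 1_{L'\text{ large}}\,\frac{w^*(L',X)^2}{w(L',X)}\right]\le\frac{2v}{M}\,w(L,X)=\frac{w(L,X)}{(qR)^2}.$$
By Cauchy–Schwarz and (W1), $\mathbb E[\mathbf 1_{L'\text{ large}}\,w^*(L',X)]\le w(L,X)/(qR)$. If $L'$ is not large, then $w^*(L',X)\le w(L',X)<1/J$. ∎

**A family of players.** For the rest of this subsection, remove the limit on the number of hints. For $I\subseteq\{1,\dots,q\}$, the player $P_I$ simulates $P$ and handles its $i$th query $y_i$ as follows.

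1. If $i\in I$ and $y_i\notin L$, it gives $y_i$ as a hint.
2. If now $y_i\in L$, it answers according to $L$. Otherwise it *invents* a uniformly random answer.

When $P$ outputs a proof, $P_I$ stops with that proof. If $|I|\le k$, then $P_I$ is a legal player of the original game.

**Claim 4.5.** *Let $|I|=k+1$. Let $B_I$ be the event that $P_I$ gives $k+1$ hints and that, for some proof $\pi$, all of them lie in $Q^O(\pi)$. Then $\Pr[B_I]\le q^{-(k+1)}/8$.*

*Proof.* Let $w_j$ be the value of $w(L,X)$ just after the $j$th hint is answered, or $0$ if there is no $j$th hint. Let $w_0=1$.

The list does not change between the end of $\mathsf{Learn}$ and the next hint, and invented answers are independent of the oracle. So (W1) and Claim 4.4 give
$$\mathbb E\,w_{j+1}\le\frac{\mathbb E\,w_j}{qR}+\frac1J .$$
Thus $\mathbb E\,w_{k+1}\le(qR)^{-(k+1)}+2/J$. By (W3) and the choice of $R$ and $J$,
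$$\Pr[B_I]\le2^s\,\mathbb E\,w_{k+1}\le q^{-(k+1)}\left(\tfrac1{16}+\tfrac1{16}\right).\qquad∎$$

**Coupling the players.** Let $L_0$ be the starting list, and let $O_0,O_1$ be independent uniform oracles extending it. Run every $P_I$ with the same $O_0,O_1$, the same coins for $P$, and the same coins for $\mathsf{Learn}$, in the following way.

Let $Z$ be the set of queries whose answers have been invented so far. An invented answer to $y$ is taken to be $O_0(y)$. The oracle of the game is
$$O_Z(x)=\begin{cases}O_1(x)&\text{if }x\in Z,\\ O_0(x)&\text{otherwise.}\end{cases}$$

For each fixed $I$, this simulates the game faithfully. A query already in $L$ never joins $Z$, so $O_Z$ always agrees with $L$. Each invented answer and each new oracle answer comes from an entry of $O_0$ or $O_1$ that has not been read before. At every moment, the values of $O_Z$ outside $L$ are also unread entries.

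Since $P$ does not repeat queries, it receives the answer $O_0(y_i)$ to $y_i$ in every run. So its queries $y_1,y_2,\dots$ and its output $\pi^*$ do not depend on $I$. Moreover, $V^{O_0}(\pi^*)$ accepts with probability $c(L_0)$. Put $Q^*=Q^{O_0}(\pi^*)$.

Until $y_i$ is handled, the run of $P_I$ depends only on $I\cap\{1,\dots,i-1\}$. We may therefore define a set $I^*$ inductively: put $i$ in $I^*$ exactly when $y_i\in Q^*$ and $y_i$ is not in the list at that moment.

The run of $P_{I^*}$ gives exactly $|I^*|$ hints. Throughout this run we have $X\subseteq Q^*$ and $Z\cap Q^*=\emptyset$. The latter implies that $V(\pi^*)$ behaves identically under $O_Z$ and under $O_0$. There are two cases.

- If $|I^*|\le k$ and $V^{O_0}(\pi^*)$ accepts, then $P_{I^*}$ wins.
- If $|I^*|>k$, let $I$ consist of its first $k+1$ elements. The runs of $P_I$ and $P_{I^*}$ agree until the $(k+1)$st hint is answered. So $B_I$ occurs in the run of $P_I$ stopped at that moment, with the current $O_Z$ as its oracle.

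There are at most $q^{k+1}$ sets of size $k+1$. By Claim 4.5, the second case has probability at most $1/8$. Hence
$$\sum_{|I|\le k}\Pr[P_I\text{ wins}]\ \ge\ c(L_0)-\tfrac18 .$$
The sum has at most $K$ terms, which proves the lemma. ∎

### 4.2 Proof of Lemma 4.3

The *value* of a position, or of a move at a position, is the winning probability under optimal play from then on. Set
$$\gamma=\frac1{48(k+1)^2K},\qquad B=\frac{2^s}\gamma,\qquad S=\left\lceil\frac{\ln(2(2^s+vB))}{\gamma^2}\right\rceil .$$
The recursive procedure $\mathsf{Est}(L,X)$ below simulates all oracle answers outside $L$ and asks no real queries.

1. **Build a menu.** Include all $2^s$ stopping moves. If $|X|<k$, also make $B$ trials for $L$, and include every hint $x\notin L$ such that some trial contains $X\cup\{x\}$.
2. **Score the moves.** Give each move on the menu the average of $S$ independent samples. For a stopping move, a sample is the indicator of a simulated win. For a hint, a sample is obtained by simulating the move and calling $\mathsf{Est}$ on the new position.
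3. **Return** the largest score.

At each position, our player runs $\mathsf{Est}$ and makes a move of largest score.

**Accuracy.** Fix an optimal move at $(L,X)$, and let $u$ be its value. If it is a hint $x$, then (W3) gives $w(L,X\cup\{x\})\ge u2^{-s}$. So it is missing from the menu with probability at most $e^{-u/\gamma}$. Restricting to the menu thus loses at most $ue^{-u/\gamma}\le\gamma$ in expectation.

Let $e_j$ be the largest expected absolute error of $\mathsf{Est}$ over positions with $j$ hints remaining, and let $e_{-1}=0$. At such a position, the mean of each score is within $e_{j-1}$ of the value of its move. The menu has at most $2^s+vB$ moves. By Fact 3.1, the largest error of a score has expectation at most $e_{j-1}+\gamma$.

It follows that $e_j\le e_{j-1}+2\gamma$, and so $e_j\le2(j+1)\gamma$. The expected value of the chosen move falls short of the optimum by at most
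$$\gamma+2(e_{j-1}+\gamma)\le(4j+3)\gamma .$$
Summing over $j=0,\dots,k$, the player loses at most $3(k+1)^2\gamma=1/(16K)$.

**Running time.** Give a call $\mathsf{Est}(L,X)$ the weight $w(L,X)$. By (W2), its menu contains at most $Bv\,w(L,X)$ hints in expectation. So it makes at most $SBv\,w(L,X)$ recursive calls in expectation. By (W1) and (W2), the expected total weight of those calls is at most $Sv\,w(L,X)$.

Thus the expected total weight at depth $i$ is at most $(Sv)^i$, and the expected number of calls at depth $i+1$ is at most $B(Sv)^{i+1}$. The depth is at most $k$, and $S\le(2Ksv)^{O(1)}$. Apart from recursion, a call takes time polynomial in $2^s,B,S,J,M,|L|$ and $\tau$. This gives the stated bound. ∎

## 5 The length of signatures

In this section the oracle returns one bit, written as $\pm1$. This loses no generality, since an $\ell$-bit answer can be viewed as $\ell$ one-bit answers.

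**Theorem 5.1.** *There is a constant $C_0$ with the following property. Consider a signature scheme whose three algorithms ask at most $q$ queries in total, and whose verification key and signature together have $b$ bits. Let*
$$t=2^{C_0(\sqrt{b\log q}+\log q)}.$$
*If there are at least $t$ messages, then some $t$-query forger succeeds with probability at least $1/4$.*

Black-box security $2^\lambda$ for $\lambda$-bit messages then forces $t\ge2^{\lambda-2}$. This implies Theorem 1.2.

To prove Theorem 5.1, we choose new parameters:
$$k=\left\lceil\sqrt{b/\log q}\right\rceil,\qquad K=(q+1)^k,\qquad N=60K,\qquad n=\lceil\log(20N)\rceil .$$
Let $R$ be the least integer satisfying
$$R\ge20qKN\qquad\text{and}\qquad k\log R>25\,(b+n+2k\log q+3),\tag{1}$$
and let $M=20KqR$. Each of $K,N,2^n,R,M$ is $2^{O(\sqrt{b\log q}+\log q)}$. We use only $2^n$ of the messages and identify them with $\{0,1\}^n$.

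The *honest experiment* generates keys, signs a uniform message $\alpha$ to obtain $\sigma$, and verifies it. Let $T$ be the transcript of $\mathsf{Gen}$, consisting of its coins, queries and answers. Let $G=\{g_1,g_2,\dots\}$ be its queries in order, with $g_i=\bot$ if there is no $i$th query. For an oracle $F$, let $F[T]$ denote $F$ overwritten by the answers in $T$.

**The learner.** Fix a sequence $I=(i_1,\dots,i_j)$ of indices in $\{1,\dots,q\}$. The learner for $I$ works in stages $0,\dots,j$. Before stage $0$ it is told $VK$, and before stage $r\ge1$ it is told $g_{i_r}$.

In each stage, it repeatedly asks the first unasked query $x$ for which
$$\Pr[x\in G\mid\text{its view so far}]\ge1/R,$$
until no such query remains. This is the learning rule of [BM07]. Let $W_I$ be the learner's final view and $L_I$ its final list.

The run for $I$ extends the run for each prefix of $I$. A query that the learner is told is in its list by the end of the following stage. Each query it asks lies in $G$ with conditional probability at least $1/R$, and these queries are distinct, so
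$$\mathbb E\,|L_I|\le qR.\tag{2}$$

**Hints.** Follow the verification of $(\alpha,\sigma)$, starting with $I$ empty. Whenever the verifier is about to ask some $g_i\notin L_I$, call this query a *hint* and append $i$ to $I$. Let $I^*$ be the final sequence. Every hint is a query of the verifier, and every query of the verifier that lies in $G$ belongs to $L_{I^*}$.

**Lemma 5.2.** $\Pr[\,|I^*|\ge k\,]\le1/6$.

We prove the lemma in Section 5.1.

**The adversary's algorithm.**

1. **Request a signature.** Obtain a signature on a uniform message $\alpha$, and verify it.
2. **Learn.** Go over every index sequence $I$ of length less than $k$, and every sequence of $|I|$ queries from that verification. Run the learner for $I$ as though it had been told these queries. Abandon the run if its view is impossible or if it needs more than $M$ queries.
3. **Forge.** For each completed run, make $N$ independent attempts. An attempt samples $\tilde T$ from the distribution of $T$ given the learner's view. It signs a uniform message $\beta$, using the signing key of $\tilde T$ and the oracle $O[\tilde T]$. It then verifies the result using $O$.

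The adversary outputs any accepted signature with $\beta\ne\alpha$. It asks at most $q+K^2(M+Nq)$ queries, which is at most $t$ if $C_0$ is large enough.

**Analysis.** For $|I|<k$, let $E_I$ be the event that the honest signature verifies and $I^*=I$. These are at most $K$ disjoint events. If $c\ge2/3$ is the probability that the honest signature verifies, their total probability is at least $c-1/6$.

For each $I$, consider the run that is told the true queries $g_{i_r}$, together with its $N$ attempts. When $E_I$ holds, this is one of the runs that the adversary starts.

Let $\hat O_I$ be $O$ with its values on $G\setminus L_I$ resampled. Given $(W_I,T)$, this oracle is uniform subject to $L_I$. So $\hat O_I$ and $T$ are independent given $W_I$, and $O=\hat O_I[T]$. Put
$$p_I=\Pr[E_I\mid W_I,\hat O_I].$$

An *ideal attempt* uses the same coins as a real attempt, but uses $\hat O_I$ in place of $O$. Let $\tilde\sigma$ be its signature. Given $(W_I,\hat O_I)$, the tuple $(\tilde T,\hat O_I[\tilde T],\beta,\tilde\sigma)$ has the same distribution as $(T,O,\alpha,\sigma)$. So it satisfies $E_I$ with probability $p_I$.

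When it does, the verifier accepts $\tilde\sigma$ under $\hat O_I[\tilde T]$ without asking any query of $\tilde T$ outside $L_I$. It therefore accepts under $\hat O_I$ as well. Also, the real attempt coincides with the ideal one unless the ideal one asks a query in $G\setminus L_I$.

Each of the following five events has probability at most $1/20$.

- *Some $E_I$ holds with $p_I<1/(20K)$.* Each $I$ contributes at most $1/(20K)$.
- *Some $E_I$ holds with $p_I\ge1/(20K)$, but all ideal attempts for $I$ are rejected.* The probability is at most $e^{-3}$.
- *An ideal attempt for some $I$ asks a query in $G\setminus L_I$.* Given $W_I$, ideal attempts are independent of $T$, and each $x\notin L_I$ lies in $G$ with probability less than $1/R$. So the probability is at most $KNq/R$.
- *Some $L_I$ has more than $M$ entries.* This follows from (2) and Markov's inequality.
- *An attempt for $I^*$ picks $\beta=\alpha$.* The probability is at most $N/2^n$.

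If some $E_I$ holds and none of these events occurs, the adversary forges. It therefore succeeds with probability at least $c-5/12\ge1/4$. ∎

### 5.1 Proof of Lemma 5.2

Suppose the lemma is false. By averaging, we can fix indices $I=(i_1,\dots,i_k)$ and positions $j_1<\dots<j_k$ such that the following event $A$ has probability at least $q^{-2k}/6$: the sequence $I^*$ begins with $I$, and for each $r\le k$, the $r$th hint is the verifier's $j_r$th query.

Let $\pi=(VK,\alpha,\sigma)$, a string of $m=b+n$ bits. Put
$$a=\log(1/\Pr[A])\le2k\log q+3,\qquad d=m+a.$$
We will show that $k\log R\le25d$, contradicting (1).

From now on, probabilities and entropies are conditioned on $A$ unless we say otherwise. The learner remains the fixed procedure defined above.

**Claim 5.3.** *Consider a deterministic procedure that is given $(T,\pi)$ and adaptively reads distinct oracle bits outside $G$. Then*
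$$\mathbb E\sum_{\text{bits read}}\phi\big(\mathbb E[\text{the bit}\mid T,\pi,\text{the earlier bits}]\big)\le d .$$

*Proof.* Take a reference distribution in which $(T,O)$ is unconditioned and $\pi$ is uniform and independent. The probability of any $(T,O,\pi)$ given $A$ is at most $2^d$ times its reference probability. So the divergence between the two distributions is at most $d$. Under the reference distribution, every bit read is fair given the past. The claim follows from the chain rule. ∎

**The entropy of the learner's view.** Let $W$ be the view of the learner for $I$, stopped just after it is told the $k$th hint. Put
$$h=H(VK)+\sum_{r=1}^kH(g_{i_r}\mid\text{the view at the end of stage }r-1).$$

On $A$, the $r$th hint is not in the list at the end of stage $r-1$. So, given that view, its probability in the unconditioned experiment is less than $1/R$. The divergence of the distribution of $W$ given $A$ from its unconditioned distribution is at most $a$. The chain rule therefore gives
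$$h\ge k\log R-a.\tag{3}$$

Let $f$ range over the partial views at which the learner is about to ask a query. Write $P_f$ for the probability of reaching $f$, $x_f$ for the query, and $z_f$ for its answer. Let $\mu_f=\mathbb E[z_f\mid f]$. Then
$$H(W)=h+\sum_fP_f\,(1-\phi(\mu_f)).\tag{4}$$

We have $H(O)\ge|D|-a$. On the other hand, $O$ is determined by $W$ and the unasked bits, so $H(O)\le H(W)+|D|-\sum_fP_f$. Together with (4), this gives
$$\sum_fP_f\,\phi(\mu_f)\le h+a.\tag{5}$$

Let $Y$ consist of $\pi$ and the answers to the verifier's first $j_k-1$ queries. We estimate $H(W,Y)$ by revealing it in two different orders.

**First order: the learner, then the verifier.** Let $\nu$ be the expected number of queries of $Y$ that are not asked in $W$. On $A$, these queries lie outside $G$. Apply Claim 5.3 to the procedure that runs the learner and then the verifier. It gives $H(Y\mid W,T,\pi)\ge\nu-d$, and hence
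$$H(W,Y)\ge H(W)+\nu-d.\tag{6}$$

**Second order: interleaved.** First reveal $\pi$. Then, for $r=1,\dots,k$, reveal:

1. stage $r-1$ of the learner;
2. the verifier's remaining answers before position $j_r$;
3. the $r$th hint.

In this order, $VK$ is determined by $\pi$. Each hint is also determined by the past, since it is the verifier's next query.

Call a query of the learner *old* if the verifier asked it earlier in this order. On $A$, **an old query lies outside $G$**. Indeed, by the definition of hints, every query in $G$ is already in the learner's list when its answer is revealed to the verifier. Let
$$\rho_f=\Pr[x_f\text{ is old}\mid f],\qquad \delta_f=\mathbb E[z_f\,\mathbf 1_{x_f\text{ old}}\mid f].$$

The expected number of verifier queries that are not already in the learner's list is $\nu+\sum_fP_f\rho_f$. Each contributes at most one bit of entropy. The learner's old queries contribute nothing. Therefore
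$$H(W,Y)\le m+\nu+\sum_fP_f\Big(\rho_f+(1-\rho_f)\,H(z_f\mid f,\ x_f\text{ not old})\Big).$$

Consider the bit obtained from $z_f$ by substituting a fresh fair bit whenever $x_f$ is old. Its mean given $f$ is $\mu_f-\delta_f$. By concavity of entropy, the expression in parentheses is at most $1-\phi(\mu_f-\delta_f)$. Comparing with (4) and (6), we obtain
$$h\le m+d+\sum_fP_f\big(\phi(\mu_f)-\phi(\mu_f-\delta_f)\big).\tag{7}$$

**Claim 5.4.** $\sum_fP_f\,\delta_f^2\le8d$.

*Proof.* Since old queries lie outside $G$, we have $\delta_f=\delta'_f-\delta''_f$, where
$$\delta'_f=\mathbb E[z_f\,\mathbf 1_{x_f\notin G}\mid f],\qquad \delta''_f=\mathbb E[z_f\,\mathbf 1_{x_f\notin G,\ x_f\text{ not old}}\mid f].$$

Consider the procedure that is given $(T,\pi)$ and follows the first order. At $f$, it reads a new oracle bit exactly when $x_f\notin G$. Its past determines both $f$ and whether this event occurs. So Claim 5.3, the convexity of $\phi$ and $\phi(0)=0$ give $\sum_fP_f\,\phi(\delta'_f)\le d$.

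The procedure that follows the interleaved order reads a new bit at $f$ exactly when $x_f\notin G$ and $x_f$ is not old. The same argument gives $\sum_fP_f\,\phi(\delta''_f)\le d$.

Finally, by Fact 3.2, $\delta_f^2\le2(\delta_f')^2+2(\delta_f'')^2\le4\phi(\delta'_f)+4\phi(\delta''_f)$. ∎

Now apply Fact 3.2 to each term of (7), and use (5) and Claim 5.4:
$$h\le m+d+\tfrac34(h+a)+4d\le\tfrac34h+6d .$$
So $h\le24d$. By (3), $k\log R\le h+a\le25d$, which contradicts (1). ∎

## 6 Extensions

### 6.1 Randomized verifiers

Suppose an argument has a randomized verifier $V$, completeness $0.9$, and $(t,\varepsilon)$-soundness with $\varepsilon\le1/15$. Let $\omega$ consist of $r=\lceil32(s+1+\log(1/\varepsilon))\rceil$ independent random tapes. Let $V_\omega$ be the deterministic verifier that accepts when at least $3r/8$ of the corresponding runs of $V$ accept.

Fix an oracle. By Hoeffding's inequality, except with probability $\varepsilon$ over $\omega$, the acceptance frequency of every proof is within $1/8$ of its acceptance probability. This has two consequences.

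- The honest proof has acceptance probability at least $1/2$ with probability at least $0.8$. So the average completeness of $V_\omega$ is at least $0.8-\varepsilon\ge2/3$.
- Outside the exceptional event, a proof accepted by $V_\omega$ is accepted by $V$ with probability at least $1/4$. So a $t$-query prover that knows $\omega$ cheats with probability at most $5\varepsilon$.

The success bound in Theorem 4.1 is linear in $c$, so it can be averaged over $\omega$. Theorem 1.1 therefore holds for $V$, with $rv$ in place of $v$ and $5\varepsilon$ in place of $\varepsilon$.

The same reduction applies to signatures. We take the union bound over the triples $(VK,\alpha,\sigma)$ used in the attack, and $r=O(b+\log q)$ tapes make the exceptional probability at most $1/15$. The bound $c-5/12$ of Section 5 is also linear in $c$. So the forger still succeeds with constant probability, and Theorem 1.2 follows with a larger constant.

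### 6.2 Interactive arguments

Consider a $(2^\lambda,2^{-\lambda})$-sound public-coin argument with a constant number $r$ of challenges. Suppose that the prover sends $s$ bits in total and that $q,v\le2^{o(\lambda)}$.

Apply the Fiat–Shamir transformation [FS86], deriving each challenge from the transcript so far through a separate part of the oracle. This gives a non-interactive argument with $s$-bit proofs and the same completeness. The standard reduction guesses, for each challenge, which of at most $t+r$ queries first asks for it. It shows that the new argument is $(t,(t+r)^r2^{-\lambda})$-sound for every $t\le2^\lambda$.

For $t=2^{\lambda/(4r)}$ and large $\lambda$, this error is at most $2^{-\lambda/2}$. By Theorem 1.1, $s=\Omega(\lambda^2/\log q)$ unless the language can be decided in randomized time $2^{O(\lambda^2/\log q)}\mathrm{poly}(\tau)$.

## 7 Conclusions and open questions

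The nearly quadratic length of hash-based proofs and signatures is inherent in the random oracle model, whatever the structure of the verifier. Several questions remain.

- Theorem 1.2 bounds the verification key and the signature together. Must the signature be long even when the key may be arbitrarily long?
- Our constants are far from those of practical schemes. What are the optimal leading constants?
- Do the bounds hold for ideal permutations and ideal ciphers of every block length, or when the honest parties make quantum queries?
- Does the bound for interactive arguments hold with many rounds, or with private coins?
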